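\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\nn}{\N[\frac{1}{4}]}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\Delta}
\newcommand{\ga}{\Gamma}
\newcommand{\pp}{{\mathcal P}}
\newcommand{\yy}{{\mathcal Y}}
\newcommand{\ttt}{{\mathcal T}}
\newcommand{\td}{\widetilde d}
\newcommand{\sko}{^{(1)}}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Tame filling invariants and a conjecture of Tschantz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit finite presentation of a group that is not tame
combable, proving a conjecture of Tschantz. The group has no
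finite-valued extrinsic tame filling function, and it is neither
stackable nor quasi-simply filtered. Nevertheless its presentation is
aspherical, its Dehn function is polynomially bounded, and it has linear
diameter functions and a linear intrinsic tame filling function.
We also show that a finitely presented group has a finite-valued
extrinsic tame filling function exactly when it is tame combable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The diameter functions of a finitely presented group record how far from
its basepoint a van Kampen diagram $\dd$ must reach, in terms of the length
of its boundary. Distance may be measured in $\dd$, which gives the
intrinsic diameter function, or after applying the natural map
$\pi_\dd$ to the Cayley complex $X$, which gives the extrinsic one.
Brittenham and Hermiller~\cite{BH} refined both invariants by asking that
$\dd$ be swept out by paths which, having once gone far from the
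basepoint, never come back close to it.

To be precise, let $Y$ be a 2-complex with base vertex $y$, and let $Z$ be
a subcomplex of $Y\sko$ containing $y$. A {\em 1-combing} of $(Y,Z)$ is a
homotopy $\Psi:Z\times[0,1]\to Y$ from the constant map at $y$ to the
inclusion, which fixes $y$ and keeps the vertices of $Z$ in $Y\sko$.
For a nondecreasing function $f:\nn\to\nn$, a map
$\psi:Z\times[0,1]\to Y$ is {\em $f$-tame} if
\[
\td(\psi(p,s))\le f\bigl(\td(\psi(p,t))\bigr)
\qquad\text{for all } p\in Z \text{ and } s<t.
\]
Here $\td$ is the coarse distance to the basepoint, recalled in
Section~\ref{sec:notation}.

\begin{definition}[\cite{BH}]
The function $f$ is an {\em intrinsic} [respectively, {\em extrinsic}]
{\em tame filling function} for a finite presentation if each word
representing the identity has a van Kampen diagram $\dd$ with a 1-combing
$\Psi$ of $(\dd,\partial\dd)$ for which $\Psi$ [respectively,
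$\pi_\dd\circ\Psi$] is $f$-tame.
\end{definition}

One function has to serve for words of every length, so the first question
is whether a finite-valued $f$ exists at all. The second is whether $f$
can be taken equivalent to the corresponding diameter function, which
is a lower bound for it~\cite[Proposition~3.2]{BH}. In the intrinsic case
Hayes~\cite{Hayes} answered both questions affirmatively; he reports that
existence was also obtained by Nu'Man and Riley. Both questions are left
open in~\cite{BH,Hayes} in the extrinsic case.

The extrinsic case is tied to the tame combings of Mihalik and
Tschantz~\cite{MT}, since a group with a finite-valued extrinsic tame
filling function is tame combable~\cite[Corollary~4.5]{BH}.
Asynchronously automatic groups and semihyperbolic groups are tame
combable~\cite{MT}, as are stackable groups~\cite{BH}. Tschantz
conjectured that some finitely presented group is not
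(see~\cite[Section~1]{BH}). Our main result proves this conjecture and
answers both extrinsic questions in the negative.

\begin{theorem}\label{thm:main}
There is a group $\ga$, given by an explicit presentation with $30$
generators and $55$ relators, with the following properties.
\begin{enumerate}
\item $\ga$ is not tame combable and is not quasi-simply filtered.
\item No finite presentation of $\ga$ has a finite-valued extrinsic tame
filling function.
\item The presentation 2-complex is aspherical.
\item The intrinsic and extrinsic diameter functions are linear, there is
a linear intrinsic tame filling function, and the Dehn function is
$O(n^4)$.
\end{enumerate}
\end{theorem}

The diameter functions of an infinite group are at least linear, so the
gap between (2) and (4) is the largest possible. The dimension in (3) is
also optimal, because free groups are tame combable.

In Section~\ref{sec:tucker} we identify the obstruction that we will use.
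Say that a Cayley complex $X$ has the {\em Tucker property} if
$\pi_1(X\sm\Sigma)$ is finitely generated for every finite union $\Sigma$
of open 2-cells.

\smallskip
\noindent{\bf Theorem~\ref{thm:equiv}.} {\em
For a finitely presented group $G$ the following are equivalent:
\begin{enumerate}
\item Some finite presentation of $G$ has a finite-valued extrinsic tame
filling function.
\item $G$ is tame combable.
\item The Cayley complex of every finite presentation of $G$ has the
Tucker property.
\end{enumerate}}
\smallskip

\noindent The equivalence of (2) and (3) is due to Mihalik and
Tschantz~\cite{MT}, who remove finite subcomplexes rather than open
2-cells. The new part is that these conditions imply (1), which is the
converse of~\cite[Corollary~4.5]{BH}.

In Section~\ref{sec:example} we construct $\ga$, starting from the group
\begin{equation}\label{eq:Q}
Q=\langle\, m,\ x_n\ (n\in\Z)\mid x_{n-1}=x_n m x_n^{-1}\ (n\in\Z)\,\rangle .
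\end{equation}
This group is not finitely generated, yet it is killed by the single
relation $m=1$.

\smallskip
\noindent{\bf Theorem~\ref{thm:puncture}.} {\em
The Cayley complex $X$ of $\ga$ has an open 2-cell $\sigma$ such that
$\pi_1(X\sm\sigma)\cong Q$.}
\smallskip

\noindent Such behavior is familiar from the Whitehead manifold; the
difficulty is to produce it in the universal cover of a finite complex.
We use the device, going back to Higman~\cite{Higman} and
Baumslag~\cite{Baumslag}, of making infinitely many relators conjugate to
one another by a stable letter. Before doing so, we cut each relator of
$Q$ into eight triangles, and we give each of the eight families of
triangles its own stable letter. The subgroup generated by any one family
is unaffected by the relation $m=1$. As a result, the normal closure
of $m$ is a free product of conjugates of $Q$, in the manner of Cohen and
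Lyndon~\cite{CL}, at every stage of the construction.

The example also answers the question, posed in~\cite{BH}, of whether
some finitely presented group fails to be stackable.

\smallskip
\noindent{\bf Corollary~\ref{cor:stack}.} {\em
No group quasi-isometric to $\ga$ is tame combable, is stackable, or has a
finite complete rewriting system.}
\smallskip

\noindent In particular, a finite classifying space and a solvable word
problem together do not guarantee a finite complete rewriting system.

Tame combable groups are quasi-simply filtered (QSF) by~\cite{MT}, and the
converse is part of~\cite[Theorem~1.1]{FO}. We use neither implication.
The preprint of Po\'enaru~\cite[Theorem~A]{Poenaru} asserts that every
finitely presented group is QSF, and Theorem~\ref{thm:main}(1) contradicts
that assertion. We have not tried to locate the discrepancy in that work.
In view of it, we derive the failure of both properties for the Cayley
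complex of $\ga$ directly from the definitions, using only HNN extensions
and elementary topology.

Finally, in Section~\ref{sec:diameter} we prove the upper bounds in
Theorem~\ref{thm:main}(4). We do not decide whether a group that is tame
combable must have an extrinsic tame filling function equivalent to its
extrinsic diameter function.

\section{Notation}\label{sec:notation}

Let $\pp=\langle A\mid R\rangle$ be a finite presentation of a group $G$
in which no generator represents the identity $\ep$. Words are taken over
$A^{\pm1}$, and $l(w)$ is the length of a word or edge path $w$. As
in~\cite{BH}, relators need not be freely reduced and diagrams need not be
reduced. We do not insist that presentations be symmetric, since
symmetrizing does not change the van Kampen diagrams.

The Cayley complex $X$ has vertex set $G$ and basepoint $\ep$. We write
$S(n)$ for the set of vertices at distance $n$ from $\ep$, and $B(n)$ for
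the largest subcomplex whose vertices are at distance at most $n$ from
$\ep$. Homotopies of paths fix the endpoints.

In a based 2-complex, the {\em coarse distance} $\td(p)$ of a vertex $p$
is its distance to the basepoint in the 1-skeleton. On an open edge, $\td$
is the distance to the midpoint of that edge. On an open 2-cell, it is
$\frac14$ less than the largest value on the open edges of its boundary.
We need only the following property: if all relators have length at most
$k$, then $|\td(p)-\td(v)|\le k$ whenever $v$ is a vertex of a closed cell
containing $p$.

A 1-combing $\Psi$ of $(X,X\sko)$ is {\em tame} if for each compact
$C\subseteq X$ there is a compact $D\subseteq X$ such that, for every
vertex or closed edge $e$, the set $\Psi^{-1}(C)\cap(e\times[0,1])$ lies
in one path component of $\Psi^{-1}(D)\cap(e\times[0,1])$. Note that $D$
does not depend on $e$. The group $G$ is {\em tame combable}~\cite{MT} if
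the Cayley complex of some finite presentation has a tame 1-combing.

The complex $X$ is {\em QSF} if for each compact subpolyhedron $C$ there
are a compact simply connected polyhedron $K$ and a PL map $h:K\to X$
restricting to a PL homeomorphism $h^{-1}(C)\to C$. Brick and
Mihalik~\cite{BM} showed that this depends only on $G$.

We refer to~\cite{LS} for van Kampen diagrams and Britton's lemma, and
to~\cite{SW,Serre} for graphs of groups and of spaces. HNN extensions may
have several stable letters.

\section{Tame filling functions and the Tucker property}\label{sec:tucker}

This section is devoted to Theorem~\ref{thm:equiv}. We begin with two
lemmas, which are versions of results in~\cite{MT}.

\begin{lemma}\label{lem:indep}
If the Cayley complex of one finite presentation of $G$ has the Tucker
property, then so does that of every other.
\end{lemma}

\begin{proof}
Suppose that $X$ has the property. Let $X'$ be another Cayley complex for
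$G$, and let $\Sigma'$ be a finite union of its open 2-cells. Writing each
generating set in terms of the other gives maps $\alpha:X\sko\to (X')\sko$
and $\beta:(X')\sko\to X\sko$ that fix the common vertex set $G$.

A loop in $X'$ bounds a disk with compact image, so all but finitely many
of its translates are null-homotopic in $X'\sm\Sigma'$. This has two
consequences. First, $\alpha$ extends to a map
$X\sm\Sigma\to X'\sm\Sigma'$ for some finite union $\Sigma$ of open
2-cells; the image $H$ of the induced map on $\pi_1$ is finitely
generated. Second, all but finitely many edges $e$ of $X'$ are homotopic
to $\alpha\beta(e)$ in $X'\sm\Sigma'$.

Choose edge paths $\gamma_g$ in $X$ from $\ep$ to each $g\in G$, with
$\gamma_\ep$ constant. Then $\pi_1(X'\sm\Sigma')$ is generated by the loops
$\alpha(\gamma_g)\,e\,\alpha(\gamma_h)^{-1}$, where $e$ is an edge of $X'$
from $g$ to $h$. All but finitely many of these lie in $H$.
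\end{proof}

\begin{lemma}\label{lem:square}
Let $D$ be a finite connected subcomplex of $X$ containing $\ep$, and let
$\Sigma$ be a union of open 2-cells of $D$. Let $F:[0,1]^2\to X$ map the
boundary of the square into $X\sko$ and the bottom side to $\ep$. Suppose
that the bottom side and $F^{-1}(\Sigma)$ lie in one path component $U$ of
$F^{-1}(D)$. Then the boundary loop of $F$ lies in the image of
$\pi_1(D\sm\Sigma,\ep)\to\pi_1(X\sm\Sigma,\ep)$.
\end{lemma}

\begin{proof}
Let $Z$ consist of one point from each cell of $\Sigma$, and let $D'$ be a
small open regular neighborhood of $D$. Then $X\sm Z$ and $D'\sm Z$
deformation retract onto $X\sm\Sigma$ and $D\sm\Sigma$. Divide the square
into a grid so fine that each closed grid square meeting $U$ is mapped
into $D'$, and let $P$ be the union of these grid squares. It is a
connected planar complex containing the bottom side, and the other closed
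grid squares miss $F^{-1}(Z)$.

The outer boundary circuit of $P$, based at $(0,0)$, is homotopic to
$\partial[0,1]^2$ within the union of $\partial[0,1]^2$ and the grid
squares outside $P$. Applying $F$ gives a homotopy in $X\sm Z$ from the
boundary loop of $F$ to a loop in $D'\sm Z$.
\end{proof}

\begin{theorem}\label{thm:equiv}
For a finitely presented group $G$ the following are equivalent:
\begin{enumerate}
\item Some finite presentation of $G$ has a finite-valued extrinsic tame
filling function.
\item $G$ is tame combable.
\item The Cayley complex of every finite presentation of $G$ has the
Tucker property.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is~\cite[Corollary~4.5]{BH}. We prove
$(2)\Rightarrow(3)$ and $(1)\Rightarrow(3)$ directly, since these are the
implications needed for Theorem~\ref{thm:main}. By Lemma~\ref{lem:indep},
in each case it is enough to treat the Cayley complex $X$ given by the
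hypothesis. Let $\Sigma$ be a finite union of open 2-cells of $X$. We will
find a finite connected subcomplex $D$ for which
$\pi_1(D\sm\Sigma)\to\pi_1(X\sm\Sigma)$ is onto.

\smallskip
\noindent$(2)\Rightarrow(3)$:
Apply the definition of a tame 1-combing $\Psi$ to
$C=\overline\Sigma\cup\{\ep\}$, and enlarge the resulting set $D$ to a
finite connected subcomplex. For each edge $e$, the restriction of $\Psi$
to $e\times[0,1]$ satisfies the hypothesis of Lemma~\ref{lem:square}. The
boundary loops of these squares generate $\pi_1(X\sko)$, and hence
generate $\pi_1(X\sm\Sigma)$.

\smallskip
\noindent$(1)\Rightarrow(3)$:
Let $f$ be an extrinsic tame filling function and let $n$ bound $\td$ on
$\Sigma$. Let $D$ be a ball containing all points with
$\td\le\max\{n,f(n)\}$. Given an edge loop at $\ep$, choose a diagram
$\dd$ for it and a 1-combing $\Psi$ with $\pi_\dd\circ\Psi$ $f$-tame.
Put $F(x,t)=\pi_\dd\Psi(\vartheta(x),t)$, where $\vartheta$ parametrizes
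the boundary circuit of $\dd$. The top side of $F$ is the given loop, and
the other three sides are constant. If $F(x,t)\in\Sigma$, then
$F(x,s)\in D$ for all $s\le t$. So Lemma~\ref{lem:square} applies again.

\smallskip
\noindent$(3)\Rightarrow(1)$:
Let $X$ be the Cayley complex of a finite presentation on a set $A$, and
choose $k\ge4$ so that its relators have length at most $k-2$. We prove
(1) for the presentation on $A$ whose relators are all nonempty words of
length at most $k$ that represent $\ep$. A {\em move} on an edge path
replaces a nonempty subpath $u$ by a nonempty path $v$ with the same
endpoints, where $l(u)+l(v)\le k$.

\smallskip
\noindent{\em Step 1: Pushing loops inward.}
Let $O_r$ be the largest subcomplex of $X$ whose vertices are at distance
at least $r$ from $\ep$. Removing from $X$ the finitely many open 2-cells
outside $O_r$ leaves $O_r$ together with finitely many edges and vertices.
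The fundamental group of each component of $O_r$ is therefore a free
factor of a finitely generated group, and so is finitely generated. Since
$S(r)$ is finite, there is an integer $r^+>r$ such that every edge path in
$O_r$ with ends in $S(r)$ is homotopic in $O_r$ to an edge path in
$B(r^+)$. Put $r_0=0$ and $r_{i+1}=r_i^+$.

Up to backtracking, the edge paths in the finite complex
$O_{r_i}\cap B(r_{i+2})$ with ends in $S(r_i)$ are concatenations of paths
from a finite list of such paths. Hence there is $\rho_i\ge r_{i+2}$ such
that all of them can be homotoped into $B(r_{i+1})$ within
$O_{r_i}\cap B(\rho_i)$. We take the $\rho_i$ increasing, and $\rho_0$ so
large that every loop in $B(r_2)$ is null-homotopic in $B(\rho_0)$.

Each of these homotopies is a sequence of insertions and deletions of
relators and backtracks, and on a nonempty path it can be carried out by
moves. To do so, replace the first edge $e$ by $ee^{-1}e$ and retain the
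initial $ee^{-1}$, which lies in $B(r_{i+1})$. Each later insertion or
deletion, taken together with the preceding edge, is then a move.

Let $i\ge1$, and consider a nonempty loop at $\ep$ in $B(r_{i+2})$.
Treating each of its maximal nonempty subpaths in $O_{r_i}$ in this way
carries the loop into $B(r_{i+1})$. Call the moves used {\em moves of
stage $i$}. Likewise, moves {\em of stage $0$} carry a nonempty loop in
$B(r_2)$ to a loop $ee^{-1}$. Every vertex involved in a move of stage $i$
has distance from $\ep$ in $[r_i,\rho_i]$.

Thus each nonempty loop $w$ at $\ep$ gives a sequence
$w=w_0,w_1,\dots,w_N=ee^{-1}$ in which $w_j$ comes from $w_{j-1}$ by a
move $u_j\to v_j$, and the stage is a nonincreasing function of $j$.

\smallskip
\noindent{\em Step 2: The diagram and its 1-combing.}
Let $\dd_N$ be a single edge. Given a diagram $\dd_j$ for $w_j$, draw in
its outer region a new arc labeled like $u_j$, joining the ends of the
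subpath $v_j$ of the boundary circuit. Fill the region between them with a
2-cell $\sigma_j$. The result is a diagram $\dd_{j-1}$ for $w_{j-1}$.

Deformation retract $\dd_{j-1}$ onto $\dd_j$ by collapsing $\sigma_j$ from
one edge of the new arc, and then shrinking the rest of the arc to its
ends. Points move only within $\overline\sigma_j$, and vertices move to
vertices through the 1-skeleton. Perform these retractions for
$j=1,\dots,N$, and then shrink $\dd_N$ to the basepoint. We count this last
step as having stage $0$ and write $\overline\sigma_{N+1}=\dd_N$. Reversing
time gives a 1-combing $\Psi$ of $(\dd,\partial\dd)$, where $\dd=\dd_0$.

\smallskip
\noindent{\em Step 3: Tameness.}
Let $s<t$, and put $q=\Psi(p,t)$, $q'=\Psi(p,s)$ and $n=\td(\pi_\dd(q))$.
Either $q'=q$, or $q\in\overline\sigma_j$ and
$q'\in\overline\sigma_{j'}$ for some $j\le j'$. In the latter case, let
$i$ be the stage of the $j$th step. Then $r_i\le n+k$ and
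$\td(\pi_\dd(q'))\le\rho_i+k$. Hence $\pi_\dd\circ\Psi$ is $f$-tame for
the finite-valued function
\[
f(n)=n+k+\max\{\rho_i\mid r_i\le n+k\},
\]
which does not depend on $w$.
\end{proof}

\section{A group that is not tame combable}\label{sec:example}

\subsection{The presentation}

Throughout, $j$ ranges over $1,\dots,8$ and is read modulo $8$, and $n$
ranges over $\Z$. Let $\yy=\{a,b,z_1,\dots,z_8\}$. The generators of $\ga$
are
\[
c,\quad d,\quad y\ (y\in\yy),\quad t_y\ (y\in\yy),\quad s_1,\dots,s_8 .
\]
For $y\in\yy$ write $y_n=t_y^{\,n}\,y\,t_y^{-n}$; when $y=z_j$ this word
is written $z_{j,n}$. Put
\begin{align*}
(u_{1,n},\dots,u_{8,n})&=
(a_n,\ b_n,\ c,\ d,\ b_n^{-1},\ a_n^{-1},\ b_{n-1}^{-1},\ a_{n-1}^{-1}),\\
T_{j,n}&=z_{j,n}\,u_{j,n}\,z_{j+1,n}^{-1}.
\end{align*}
Let $\yy_j$ be the set of elements of $\yy$ occurring in $T_{j,n}$. It
consists of $z_j$ and $z_{j+1}$, together with $a$ if $j=1,6,8$, and with
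$b$ if $j=2,5,7$. The relations of $\ga$ are, for all $j$:
\begin{itemize}
\item[(R1)] $T_{j,0}=1$;
\item[(R2)] $s_jt_ys_j^{-1}=t_y$ and $s_jys_j^{-1}=t_yyt_y^{-1}$ for
$y\in\yy_j$;
\item[(R3)] $s_3cs_3^{-1}=c$ and $s_4ds_4^{-1}=d$;
\item[(R4)] $cd=1$.
\end{itemize}
There are $30$ generators and $8+44+2+1=55$ relations. Let $\widehat\ga$
be the group with the same generators and the relations (R1)--(R3) only.

\subsection{The HNN structure}\label{subsec:hnn}

We first record what we need about the group $Q$ of~\eqref{eq:Q}.

\begin{lemma}\label{lem:Q}
The group $Q$ is the normal closure of $m$, and it is the strictly
increasing union of the subgroups $\langle m,x_n\rangle$, each free of
rank two. In particular $Q$ is locally free and not finitely generated.
\end{lemma}

\begin{proof}
Each $x_n$ is conjugate to $m$. The presentation exhibits $Q$ as the direct
limit of copies of the free group on $m,x$ under the endomorphism
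$m\mapsto m$, $x\mapsto xmx^{-1}$. This endomorphism is injective because
the two images do not commute. It is not surjective, even after
abelianizing.
\end{proof}

Let $\widehat H$ be a group containing $Q$. Call a surjection
$\widehat H\to H$ a {\em Cohen--Lyndon map} if its kernel is the free
product of the subgroups $gQg^{-1}$, $g\in\ttt$, for some set
$\ttt\subseteq\widehat H$ that contains $1$ and maps bijectively onto $H$.
The basic example is the retraction $Q*H\to H$, with $\ttt=H$.

\begin{lemma}\label{lem:CL}
Let $\widehat H\to H$ be a Cohen--Lyndon map that is injective on each of
the subgroups $E_i\le\widehat H$, and let $\phi_i$ be an automorphism of
$E_i$. Let $\widehat H^*$ and $H^*$ be the HNN extensions of $\widehat H$
and $H$ whose stable letters induce the $\phi_i$. Then the induced map
$\widehat H^*\to H^*$ is a Cohen--Lyndon map.
\end{lemma}

\begin{proof}
Let $N$ and $M$ be the kernels of $\widehat H\to H$ and
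$\widehat H^*\to H^*$. Since $H$ embeds in $H^*$, we have
$M\cap\widehat H=N$ and $M\cap E_i=1$. So $M$ acts on the Bass--Serre tree
of $\widehat H^*$ with trivial edge stabilizers, and the stabilizer of the
vertex $g\widehat H$ is $gNg^{-1}$. The quotient graph has vertex set
$H^*/H$ and edge set $\coprod_i H^*/E_i$; it is the Bass--Serre tree of
$H^*$.

Lift this quotient to a subtree through the base vertex, and write the
vertices of the lift as $g\widehat H$ with $g\in\ttt'$, where
$1\in\ttt'$. The lift is a fundamental domain for $M$, so $M$ is the free
product of the groups $gNg^{-1}$, $g\in\ttt'$
(see~\cite[Section~I.4]{Serre}). If $\ttt$ is the set belonging to
$\widehat H\to H$, then $\ttt'\ttt$ maps bijectively onto $H^*$ and has
the required property.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $H^*$ be an HNN extension of $H$ whose stable letters $t_i$ $(i\in I)$
induce automorphisms of subgroups $E_i$. Let $J\subseteq I$, and let
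$E\le H$ contain $E_i$ for all $i\in J$. Then
$E^*=\langle E,\ t_i\ (i\in J)\rangle$ is the corresponding HNN extension
of $E$. Moreover, every Britton-reduced expression in $H^*$ for an element
of $E^*$ has its stable letters indexed by $J$ and its coefficients in
$E$.
\end{lemma}

\begin{proof}
An expression that is reduced in the HNN extension of $E$ is also reduced
in $H^*$, so the first claim follows from Britton's lemma. By the same
lemma, two reduced expressions for one element have the same sequence of
stable letters, and corresponding coefficients differ by left and right
multiplication by elements of the subgroups $E_i$ of the adjacent stable
letters. This gives the second claim.
\end{proof}

\begin{proposition}\label{prop:structure}
The group $\widehat\ga$ contains $Q$, with $m=cd$ and $x_n=a_nb_n$, and
$\widehat\ga\to\ga$ is a Cohen--Lyndon map.
\end{proposition}

\begin{proof}
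We build $\widehat\ga$ and $\ga$ in parallel, in three steps.

\smallskip
\noindent{\em Step 1: The base groups.}
For now, treat the $y_n$ as independent symbols, and define
\[
\widehat V=\langle\, c,\ d,\ y_n\ (y\in\yy,\ n\in\Z)\mid
T_{j,n}\ (\text{all } j,n)\,\rangle,
\qquad V=\widehat V/\langle\!\langle cd\rangle\!\rangle .
\]
Both groups have an automorphism $\tau$ that fixes $c$ and $d$ and sends
$y_n$ to $y_{n+1}$. Use $T_{1,n},\dots,T_{7,n}$ to eliminate
$z_{2,n},\dots,z_{8,n}$. The relation $T_{8,n}=1$ becomes
$u_{1,n}\cdots u_{8,n}=1$. After replacing the generators $d$ and $b_n$ by
$m=cd$ and $x_n=a_nb_n$, it reads $x_nmx_n^{-1}x_{n-1}^{-1}=1$. Hence
$\widehat V$ is the free product of $Q$ and the free group on
\[
c,\qquad a_n\ (n\in\Z),\qquad \zeta_n:=z_{1,n}^{-1}\ (n\in\Z).
\]
Killing $m$ kills $Q$. So $V$ is free on the displayed elements, and
$\widehat V\to V$ is a Cohen--Lyndon map. Put
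\[
(p_{1,n},\dots,p_{8,n})=(1,\ a_n,\ 1,\ c,\ 1,\ a_n,\ 1,\ a_{n-1}).
\]
Then the following identities hold in $V$:
\begin{equation}\label{eq:inV}
d=c^{-1},\qquad b_n=a_n^{-1},\qquad
u_{j,n}=p_{j,n}^{-1}\,p_{j+1,n},\qquad z_{j,n}=\zeta_n^{-1}p_{j,n}.
\end{equation}

Consider the $\tau$-invariant subgroups
\[
E_y=\langle y_n\ (n\in\Z)\rangle \quad (y\in\yy),\qquad
E_j=\langle z_{j,n},\,u_{j,n}\ (n\in\Z)\rangle
\]
of $\widehat V$. By the relations $T_{j,n}$, we have $E_y\le E_j$ whenever
$y\in\yy_j$. Now fix $j$. By~\eqref{eq:inV}, the elements $c$, $a_n$,
$z_{j,n}$ $(n\in\Z)$ form a basis of $V$. If $j\ne3,4$, the $u_{j,n}$ map
to distinct basis elements $a_{n'}$ or their inverses. If $j=3,4$, they
are all the same element of $\widehat V$, which maps to $c^{\pm1}$. In
either case the listed generators of $E_j$ map, up to inversion, to
distinct elements of a basis of $V$.

It follows that $E_j$ is free on these generators and that
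$\widehat V\to V$ is injective on $E_j$. The map is therefore also
injective on each $E_y$, and $E_y$ is free on the $y_n$. We use the same
names for the images of these subgroups in $V$.

\smallskip
\noindent{\em Step 2: The letters $t_y$.}
Let $\widehat W$ and $W$ be the HNN extensions of $\widehat V$ and $V$ in
which $t_y$ induces $\tau$ on $E_y$, for each $y\in\yy$. By
Lemma~\ref{lem:CL}, $\widehat W\to W$ is a Cohen--Lyndon map. Writing $y$
for $y_0$, we now have $y_n=t_y^{\,n}yt_y^{-n}$, and
\[
\widehat W=\langle\, c,\ d,\ y,\ t_y\ (y\in\yy)\mid
T_{j,n}\ (\text{all } j,n)\,\rangle,
\qquad W=\widehat W/\langle\!\langle cd\rangle\!\rangle .
\]

Let $W_j=\langle E_j,\ t_y\ (y\in\yy_j)\rangle$. By Lemma~\ref{lem:sub},
this subgroup is the same HNN extension of $E_j$ whether it is formed in
$\widehat W$ or in $W$. So $\widehat W\to W$ is injective on $W_j$. The
HNN presentation also shows that $\tau|_{E_j}$ extends to an automorphism
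$\tau_j$ of $W_j$ fixing the letters $t_y$.

\smallskip
\noindent{\em Step 3: The letters $s_j$.}
Form the HNN extensions of $\widehat W$ and $W$ in which $s_j$ induces
$\tau_j$ on $W_j$. The group $W_j$ is generated by the $y$ and $t_y$ with
$y\in\yy_j$, together with $c$ if $j=3$ and $d$ if $j=4$. So the new
relations are (R2) and (R3). These imply
$s_jT_{j,n}s_j^{-1}=T_{j,n+1}$, which makes the relators $T_{j,n}$ with
$n\neq0$ redundant. The two extensions are therefore $\widehat\ga$ and
$\ga$, and Lemma~\ref{lem:CL} completes the proof.
\end{proof}

Note that each of the $30$ generators is either a stable letter or a
nontrivial element of $V$, and so none is trivial in $\ga$.

\subsection{Removing one 2-cell}

From now on $X$ is the Cayley complex of the presentation (R1)--(R4), and
$\sigma$ is the open 2-cell attached along the loop labeled $cd$ at $\ep$.

\begin{theorem}\label{thm:puncture}
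There is an isomorphism $\pi_1(X\sm\sigma,\ep)\cong Q$ taking the loops
labeled $cd$ and $ab$ to $m$ and $x_0$.
\end{theorem}

\begin{proof}
Let $\widehat X$ be obtained from $X$ by removing all of the open 2-cells
labeled $cd$. It is the cover of the presentation complex of
$\widehat\ga$ that corresponds to the kernel of $\widehat\ga\to\ga$. By
Proposition~\ref{prop:structure}, $\pi_1(\widehat X,\ep)$ is the free
product of the groups $gQg^{-1}$, $g\in\ttt$, where $\ttt$ contains $1$
and maps bijectively onto $\ga$.

One cell was removed at each vertex of $X$. If the cell at the image of
$g\in\ttt$ is joined to $\ep$ by a path labeled by a word for $g$, then
its attaching loop represents $gmg^{-1}$. By Lemma~\ref{lem:Q}, restoring
this cell kills exactly the free factor $gQg^{-1}$. Restoring all cells
other than $\sigma$ leaves the factor $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
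Since $Q$ is not finitely generated, $X$ does not have the Tucker
property. By Theorem~\ref{thm:equiv}, $\ga$ is not tame combable, and (2)
holds.

Suppose that $X$ is QSF. Let $C$ be the union of $\overline\sigma$ and the
loop labeled $ab$ at $\ep$, and let $h:K\to X$ be as in the definition.
Then $h^{-1}(\sigma)$ is open in $K$ and maps homeomorphically onto
$\sigma$. Choose a closed PL disk $\delta\subset\sigma$, and put
$K'=K\sm h^{-1}(\operatorname{int}\delta)$. The simply connected space $K$
is obtained from the compact polyhedron $K'$ by attaching one disk. So
$K'$ is connected, and $\pi_1(K')$ is finitely generated and is the normal
closure of one element.

The image $H$ of $\pi_1(K')$ in
$\pi_1(X\sm\operatorname{int}\delta,\ep)\cong Q$ has the same two
properties. By Lemma~\ref{lem:Q} it is free. Its abelianization is cyclic,
so $H$ is cyclic. But the loops $cd$ and $ab$ lift to $K'$, so $H$
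contains the rank two free group $\langle m,x_0\rangle$. This is a
contradiction.
\end{proof}

\begin{corollary}\label{cor:stack}
No group quasi-isometric to $\ga$ is tame combable, is stackable, or has a
finite complete rewriting system.
\end{corollary}

\begin{proof}
A group with one of these properties has a finite-valued extrinsic tame
filling function, by Theorem~\ref{thm:equiv},
\cite[Theorem~5.2]{BH} and \cite[Proposition~5.6]{BH} respectively. The
existence of such a function is a quasi-isometry invariant of finitely
presented groups~\cite[Theorem~6.1]{BH}.
\end{proof}

\subsection{Asphericity}

We follow the three steps of Proposition~\ref{prop:structure}, using the
fact that a graph of aspherical spaces with $\pi_1$-injective attaching
maps is aspherical~\cite{SW}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The homotopy type of a presentation complex is unchanged by freely or
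cyclically reducing a relator, and by eliminating a generator using a
relator in which it occurs exactly once. In the presentation
$\langle c,d,y_n\mid T_{j,n},\,cd\rangle$ of $V$, eliminate the $z_{j,n}$
with $j\ne1$, and then $d$. The remaining relators reduce to
$b_{n-1}^{-1}a_{n-1}^{-1}$, and eliminating the $b_n$ leaves no relators.
So this presentation is aspherical. The same holds for the presentation of
$E_j$ by the relators $T_{j,n}$ $(n\in\Z)$ and the generators occurring in
them, as one sees by eliminating the $z_{j+1,n}$.

Adjoin the stable letters $t_y$ along the free groups $E_y$, and eliminate
the $y_n$ with $n\ne0$. It follows that the complex $K_W$ of the
presentation $\langle c,d,y,t_y\mid T_{j,n},\,cd\rangle$ of $W$ is
aspherical. So is its subcomplex $K_j$ formed by the closed cells
$T_{j,n}$ $(n\in\Z)$, and $\pi_1(K_j)=W_j$.

Realize $\tau_j$ by a cellular self-map of $K_j$ that sends $y$ to
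$t_yyt_y^{-1}$, fixes the other edges, and carries the cell $T_{j,n}$ to
the cell $T_{j,n+1}$. Attach each $K_j\times[0,1]$ to $K_W$ by this map at
one end and by the inclusion at the other. The result is an aspherical
3-complex $K^+$ with fundamental group $\ga$, which contains the
presentation complex of (R1)--(R4).

The additional cells of $K^+$ are the 2-cells $T_{j,n}$ with $n\ne0$ and
the 3-cells $T_{j,n}\times[0,1]$. In the cellular chain complex of the
pair $(\widetilde{K^+},X)$, the boundary of $T_{j,n}\times[0,1]$ is
$\pm(s_jT_{j,n}-T_{j,n+1})$, where $T_{j,0}=0$. This boundary map is an
isomorphism of free $\Z\ga$-modules, since on each of the ranges $n\ge0$
and $n<0$ it is triangular with units on the diagonal. Hence $X$ is
acyclic. Being simply connected, it is contractible.
\end{proof}

\section{Diameter and intrinsic tame filling functions for $\ga$}
\label{sec:diameter}

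It remains to prove Theorem~\ref{thm:main}(4). We keep the notation of
Section~\ref{subsec:hnn}. The plan is to carry out Britton reduction over
an infinite alphabet, chosen so that each step shortens the word and moves
the endpoint of each prefix by at most one edge.

\begin{theorem}\label{thm:linear}
The presentation (R1)--(R4) has linear intrinsic diameter function, and
its Dehn function is $O(n^4)$.
\end{theorem}

\begin{proof}
Let $w$ be a word of length $L\ge1$ that represents the identity. All
subscripts $n$ below will satisfy $|n|\le L+5$, and all implied constants
are independent of $w$ and $L$.

\smallskip
\noindent{\em Step 1: Short relations.}
Write $u\approx u'$ if $u(u')^{-1}$ is freely equal to a product of
$O(L^2)$ conjugates of relators and their inverses, with conjugators of
length $O(L)$. A bounded number of such substitutions in words of length
$O(L)$ again gives a relation $\approx$.

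For $y\in\yy_j$, the word $s_jy_ns_j^{-1}$ is converted to $y_{n+1}$ by
$2|n|+1$ applications of (R2). With (R3), it follows that
$s_jT_{j,n}s_j^{-1}$ is converted to $T_{j,n+1}$ by $O(L)$ relations,
through words of length $O(L)$. Repeating this $|n|$ times gives
\[
T_{j,n}\approx s_j^{\,n}T_{j,0}s_j^{-n}\approx1 .
\]
The product $T_{1,n}\cdots T_{8,n}$ is freely equal to
\[
z_{1,n}\,(a_nb_n)\,cd\,(a_nb_n)^{-1}(a_{n-1}b_{n-1})^{-1}z_{1,n}^{-1},
\]
so (R4) gives $a_{n-1}b_{n-1}\approx1$. Consequently the
identities~\eqref{eq:inV} hold with $\approx$ in place of $=$.

\smallskip
\noindent{\em Step 2: Syllables.}
Let $\Pi=\{1,c\}\cup\{a_n,\zeta_n\mid n\in\Z\}$, a set permuted by $\tau$.
For $p,q\in\Pi$, the {\em syllable} $(p|q)$ stands for the word $p^{-1}q$,
and $\tau(p|q)=(\tau p|\tau q)$. A product
$(p_1|q_1)\cdots(p_k|q_k)$ is {\em reduced} if $p_i\ne q_i$ and
$q_i\ne p_{i+1}$ for all $i$. Any product can be made reduced by
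{\em merging}, that is, by deleting syllables $(p|p)$ and replacing
$(p|q)(q|q')$ by $(p|q')$.

Each element of $V$ is represented by exactly one reduced product. To see
this, map $V$ to the free group on symbols $\bar p$ $(p\in\Pi)$ by sending
each basis element $p$ to $\bar 1^{-1}\bar p$. A reduced product is then
sent to the freely reduced word
$\bar p_1^{-1}\bar q_1\cdots\bar p_k^{-1}\bar q_k$.

Let $\theta$ be a stable letter. If $\theta=t_y$, let $E_\theta=E_y$, with
generators $y_n$. If $\theta=s_j$, let $E_\theta=E_j$, with generators
$z_{j,n}$, $z_{j+1,n}$, $u_{j,n}$. By~\eqref{eq:inV}, each of these
generators is equal in $V$ to a syllable $(p|q)$. Joining $p$ to $q$ for
each of them gives a graph $\Lambda_\theta$ with vertex set $\Pi$. Apart
from isolated vertices, $\Lambda_{t_y}$ is a matching or a star centered
at $1$ or $c$, and $\Lambda_{s_j}$ is a union of triangles containing the
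vertex $1$.

Call $(p|q)$ {\em $\theta$-admissible} if $p$ and $q$ lie in the same
component of $\Lambda_\theta$. Merging preserves admissibility, so the
reduced product for an element of $E_\theta$ consists of
$\theta$-admissible syllables. We also call the letters $t_y^{\pm1}$ with
$y\in\yy_j$ {\em $s_j$-admissible}, and we let $\tau$ fix them. For every
$\theta$-admissible $\xi$ whose subscripts have absolute value at most
$L+1$, and for $\eta=\pm1$, we have
\begin{equation}\label{eq:shift}
\theta^\eta\,\xi\,\theta^{-\eta}\approx\tau^\eta(\xi).
\end{equation}
For a letter this is (R2). For a syllable given by an edge of
$\Lambda_\theta$ it follows from Step~1. By the description of
$\Lambda_\theta$, every other admissible syllable is freely equal to a
product of at most two such syllables, passing through $1$ or $c$.

\smallskip
\noindent{\em Step 3: Reducing $w$.}
A {\em string} is a finite sequence whose terms are syllables, stable
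letters, and inverses of stable letters. Turn $w$ into a string with $L$
terms by replacing each of its other letters by the syllable equal to it
in $V$. The subscripts that occur have absolute value at most $1$. A
{\em pinch} is a replacement
\[
\theta^\eta\,\xi_1\cdots\xi_k\,\theta^{-\eta}\ \longrightarrow\
\tau^\eta(\xi_1)\cdots\tau^\eta(\xi_k),
\]
where $k\ge0$ and each $\xi_i$ is $\theta$-admissible.

We claim that a nonempty string representing the identity admits a merge
or a pinch. Suppose that it admits no merge and no pinch with
$\theta=t_y$. By Step~2, each substring free of the letters $s_j^{\pm1}$
is then a Britton-reduced expression in $W$. If the whole string were free
of these letters, then Britton's lemma and the uniqueness of reduced
products would make it empty. So by Britton's lemma in $\ga$, it contains
a substring $s_j^\eta vs_j^{-\eta}$ in which $v$ is free of these letters
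and represents an element of $W_j$. By Lemma~\ref{lem:sub} and Step~2,
every term of $v$ is $s_j$-admissible. This proves the claim.

Each merge or pinch shortens the string and changes subscripts by at most
one. So at most $L$ operations lead to the empty string, and all
subscripts stay within $L+1$ in absolute value. Merges are free
equalities, and each pinch uses~\eqref{eq:shift} at most $L$ times.
Therefore $w$ has area $O(L^4)$.

\smallskip
\noindent{\em Step 4: Bounding the diameter.}
Let $N$ be the subgroup of the free group on the generators of $\ga$ that
is generated by the words $grg^{-1}$, where $r$ is a relator and
$l(g)\le D$. We choose $D=O(L)$ so that $Ngu=Ngu'$ whenever $l(g)\le2L$
and $u\approx u'$ is one of the substitutions used in Step~3. Say that a
word $v$ has {\em depth} at most $\rho$ if $Nv=Ng$ for some word $g$ with
$l(g)\le\rho$. For those substitutions we then have
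\begin{equation}\label{eq:coset}
Nvu=Nvu' \qquad\text{whenever $v$ has depth at most $2L$.}
\end{equation}

We show by induction on $i$ that after $i$ operations the string lies in
$Nw$, and each of its prefixes has depth at most $L+i$. Here a prefix
consists of whole terms. For $i=0$, apply~\eqref{eq:coset} from left to
right to see that each prefix lies in the same coset as the corresponding
prefix of $w$. After a merge, each prefix is freely equal to an old one.

Now suppose that operation $i+1\le L$ is a pinch, and let $v$ be the
prefix preceding it. For $0\le h\le k$ we have
\[
N\,v\,\tau^\eta(\xi_1)\cdots\tau^\eta(\xi_h)
=N\,v\,\theta^\eta\xi_1\cdots\xi_h\,\theta^{-\eta}.
\]
This is clear for $h=0$. The word on the right is an old prefix followed
by one letter, so it has depth at most $L+i+1\le2L$.
Hence~\eqref{eq:shift} and~\eqref{eq:coset} give the equality for $h+1$.
The equalities bound the depths of the prefixes ending inside the pinch,
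and the case $h=k$ shows that all later prefixes keep their cosets. This
completes the induction.

The last string is empty, so $w\in N$. Thus $w$ is freely equal to a
product of conjugates of relators and their inverses by words of length at
most $D$. Apply the usual proof of van Kampen's lemma to this product. It
starts with a wedge of 2-cells on stems of length at most $D$. It then
folds adjacent boundary edges, discards subdiagrams attached at a single
vertex, and finally adds boundary spikes. The first two operations do not
increase the distance from any remaining vertex to the basepoint, and the
vertices added by the third lie on the boundary circuit, which has length
$L$. So $w$ has a diagram of intrinsic diameter $O(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
Theorem~\ref{thm:linear} gives the bounds on the Dehn function and on the
intrinsic diameter function, and the latter bounds the extrinsic diameter
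function. The main theorem of Hayes~\cite{Hayes} states that a finite
presentation with no trivial generator has an intrinsic tame filling
function equivalent to its intrinsic diameter function, where equivalence
allows affine changes of argument and value and the addition of a linear
term. Our presentation therefore has a linear intrinsic tame filling
function.
\end{proof}

\end{document}
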